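\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\dd}{{\rm d}}
\newcommand{\fix}{{\rm fix}}
\newcommand{\rig}{{\rm rig}}
\newcommand{\crys}{{\rm crys}}
\newcommand{\prim}{{\rm prim}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\Gal}{{\rm Gal}}

\begin{document}
\title{On the Tate conjecture for hypersurfaces with many moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\addtocounter{section}{-1}

\section{Introduction}

\subsection{Foreword}
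Deligne showed that Noether's theorem remains true in positive
characteristic \cite[XIX]{SGA7}. Apart from a few cases of low degree, the
only Tate classes in the middle cohomology of the generic hypersurface of
$\PP^{2n+1}$ are the multiples of the class of a linear section. The Tate
conjecture \cite{Ta} therefore holds for this hypersurface without any cycle
having to be constructed. Once the equation is required to lie on a
subvariety of the parameter space, new Tate classes can appear, and the
conjecture asks for cycles that account for them.

We prove that {\em in every positive characteristic, the Tate conjecture holds
for the generic member of any family of smooth hypersurfaces of degree $d$ in
$\PP^{2n+1}$ whose codimension is small compared with $d^{n+2}$}. Nothing
else is assumed about the family. For surfaces in $\PP^3$, the codimension may
thus be a fixed positive proportion of the dimension of the parameter space.
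The exponent $n+2$ is the natural limit: {\em the same statement in
codimension $\binom{d+n+2}{n+2}$ would imply the Tate conjecture for all
smooth surfaces of degree $d$ in $\PP^3$}.

We also bound the degree of the cycles. It follows that {\em for $d$ large,
independently of the characteristic, the hypersurfaces containing an
$n$-plane form the unique largest family carrying a non-zero primitive Tate
class}.

\subsection{Statement of the main theorem}
Fix $n\geq1$ and put $N=2n+1$. Let $K$ be a finitely generated field of
characteristic $p>0$, with separable and algebraic closures
$K^s\subset\bar K$. Let $S=K[x_0,\dots,x_N]$, and let $f\in S_d$ define a
smooth hypersurface $X\subset\PP^N_K$.

\subsubsection{The codimension of an equation}
Let $K_0\subset K$ be the field generated by the coefficients of $f$. We put
$$c(f)=\binom{d+N}{N}-{\rm trdeg}_{\FF_p}K_0.$$
Thus $f$ is the generic point of a subvariety of codimension $c(f)$ of the
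affine space of forms of degree $d$ over $\FF_p$.

\subsubsection{Tate classes and the fixed part}
Let $\ell\neq p$ be a prime, let $h$ be the hyperplane class and let
$H=H^{2n}(X_{\bar K},\QQ_\ell(n))$. A {\em Tate class} is an element of $H$
with finite orbit under $\Gal(K^s/K)$. The Tate conjecture says that every
Tate class is algebraic, that is, a $\QQ_\ell$-linear combination of classes
of subvarieties of $X_{\bar K}$. In the other degrees the cohomology of $X$ is
spanned by powers of $h$, and there is nothing to prove.

The {\em fixed part} $H^{\fix}\subset H$ is the space of classes with finite
orbit under the smaller group $\Gal(K^s/K\bar\FF_p)$. It contains the Tate
classes.

\subsubsection{Statement}

\begin{theorem}\label{main}
There are constants $\varepsilon>0$ and $C>0$, depending only on $n$, with the
following property. If
$$c(f)+1\leq\varepsilon d^{n+2},$$
there is a reduced subscheme $Z\subset X_{\bar K}$, empty or of pure dimension
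$n$, such that
\begin{enumerate}
\item $\deg Z\leq C\,c(f)/d^n$,
\item $H^{\fix}$ is spanned by $h^n$ and the classes of the irreducible
components of $Z$,
\item the cup product is non-degenerate on $H^{\fix}$.
\end{enumerate}
\end{theorem}

Algebraic classes are Tate classes, and Tate classes lie in $H^{\fix}$. By
assertion~2 the three spaces coincide, and with assertion~3 we obtain:

\begin{cor}
If $c(f)+1\leq\varepsilon d^{n+2}$, the Tate conjecture holds for $X$, and
numerical and $\ell$-adic homological equivalence coincide on $X_{\bar K}$,
for every $\ell\neq p$.
\end{cor}

Assertion~1 gives an explicit Noether--Lefschetz theorem in characteristic $p$.

\begin{theorem}\label{nl}
There is an integer $d_0$, depending only on $n$, such that if $d\geq d_0$ and
$H^{\fix}\neq\QQ_\ell h^n$, then
$$c(f)\geq\binom{d+n}{n}-(n+1)^2.$$
Equality holds exactly when $f$ is the generic equation of a hypersurface
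containing an $n$-plane.
\end{theorem}

The next statement explains the exponent in Theorem~\ref{main}.

\begin{theorem}\label{barrier}
Fix $n$, $p$, $\ell$ and $d\geq3$. Suppose that the Tate conjecture holds for
$X$ whenever $c(f)\leq\binom{d+n+2}{n+2}$. Then it holds for all smooth
surfaces of degree $d$ in $\PP^3$ over finitely generated fields of
characteristic $p$.
\end{theorem}

Over $\mathbb C$, the counterpart of Theorem~\ref{nl} is due to Green
\cite{Gre} and Voisin \cite{Vo} for surfaces, and to Otwinowska \cite{O1} in
higher dimension and large degree. The result closest to Theorem~\ref{main} is
also due to Otwinowska \cite{O2}. For complex hypersurfaces of $\PP^N$, it says
that a Hodge class is algebraic when its Hodge locus has codimension at most a
small multiple of $d^{\,n+2^{-N}}$. Its proof uses Taylor expansions of period
integrals and analytic continuation.

In characteristic $p$, the conjecture is known for hypersurfaces of special
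type. These include many Fermat varieties \cite{Ta,SK}, and quartic surfaces
and cubic fourfolds in odd characteristic \cite{Cha,MP}; see \cite{HYZ} for
other varieties with $h^{2,0}=1$. Those results rest on a relation with curves
or abelian varieties, and Theorem~\ref{main} requires none. On the other hand,
it concerns generic members of families, and does not prove the conjecture for
their closed fibres.

\subsection{Structure of the proof}

\subsubsection{Algebraic invariants of the family}
The tangent space of the family and the Jacobian ideal generate an ideal
$\ga\subset S$. It controls the cohomology of the differential forms on the
total space (Lemma~\ref{koszul}). This is a Koszul computation of the kind that
underlies Nori's connectivity theorem \cite{No}.

\subsubsection{The family away from a subvariety}
As in \cite{O1,O2}, a bound on the Hilbert function produces equations of low
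degree with a small base locus. We obtain forms $P_1,\dots,P_n$ which cut out a
subscheme $\Sigma\subset X$ of dimension $n$ and annihilate $S/\ga$ in the
relevant degrees (Proposition~\ref{alg}). Consequently, certain cocycles modulo
$p$ become coboundaries when their order of pole along the $P_i$ is increased
by one.

This is true only for poles of bounded order, so it cannot simply be repeated
to lift the conclusion $p$-adically. The main point is that the Verschiebung of
the de Rham--Witt complex divides the order of pole by $p$. Alternating the two
operations keeps the poles bounded (Proposition~\ref{contraction}). Without
poles, the argument would be the usual passage from the Hodge filtration to the
divisibility of Frobenius, in the form given by Nygaard \cite{Ny}. Forms with
bounded poles then define a bounded subset of rigid cohomology
(Proposition~\ref{rigid}).

\subsubsection{Global study of the fixed part}
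It follows that the crystalline fixed part has slopes at most $n-1$ modulo the
classes of the components of $\Sigma$. Its average slope is $n$ by duality, so
it consists of such classes (Proposition~\ref{crysalg}). We return to
$\ell$-adic cohomology through the theory of weights for overconvergent
isocrystals, as Ambrosi does for divisors \cite{Am}, and through intersection
numbers.

\section{Algebraic invariants of the family}

The map $\Gal(K^s/K\bar\FF_p)\to\Gal(K_0^s/K_0\bar\FF_p)$ has open image, so
$H^{\fix}$ does not depend on the choice of $K\supset K_0$. In the proof of
Theorem~\ref{main} we therefore assume that $K$ is finite and separable over
$K_0$. We write $c=c(f)$. In characteristic $p$, all differential forms are
{\em absolute}, that is, taken over $\FF_p$.

\subsection{The ideal of the family}\label{ideal}
A derivation $\xi$ of $K$ acts on the coefficients of $f$. Let $\ga\subset S$ be
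the ideal generated by $f$, the partial derivatives $\partial f/\partial x_i$
and the forms $\xi f$. Its formation commutes with finite separable extensions
of $K$. The derivations of $K$ form a space of dimension ${\rm trdeg}\,K$, and
$\xi f=0$ implies $\xi=0$. Hence
$$\dim(S/\ga)_d\leq c.$$

\subsection{Forms vanishing on the hypersurface}
Let $\cR^j$ be the kernel of the surjection $\Omega^j_{\PP^N_K}\to\Omega^j_X$.

\begin{lemma}\label{koszul}
Let $t<d$ and $1\leq j\leq N$. Then $H^i(\cR^j(t))=0$ for $i<N-j$, and there
are injections
$$H^{N-j}(\cR^j(t))\hookrightarrow
\left((S/\ga)_{(j+1)d-N-1-t}\right)^\vee,$$
compatible with multiplication by homogeneous elements of $S$ as long as the
twist remains less than $d$.
\end{lemma}

\begin{proof}
We have $\cR^j=(\wedge^j\cE)(-d)$, where $\cE=\Omega^1_{\PP^N_K}(\log X)$. Put
$${\mathcal G}=\OO(-1)^{N+1}\oplus(\Omega^1_K\otimes_K\OO)\oplus\OO,$$
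and let $\dd_Kf$ be obtained by differentiating the coefficients of $f$. Since
$X$ is smooth, the map
$$\sigma=(\partial f/\partial x_0,\dots,\partial f/\partial x_N,\dd_Kf,-f)
\colon\OO(-d)\to{\mathcal G}$$
vanishes nowhere. The rule
$(u_i,\omega,v)\mapsto\sum u_i\dd x_i+\omega+v\,\dd f/f$ identifies its cokernel
$\widetilde\cE$ with the sheaf of logarithmic forms on the punctured cone over
$\PP^N_K$ that are invariant under homotheties. Contraction with the Euler
field gives an exact sequence $0\to\cE\to\widetilde\cE\to\OO\to0$. This holds
whether or not $p$ divides $d$.

Exterior multiplication by $\sigma$ gives a resolution
$$0\to\OO(-jd)\to{\mathcal G}(-(j-1)d)\to\cdots\to\wedge^j{\mathcal G}
\to\wedge^j\widetilde\cE\to0.$$
After twisting by $t-d$, the resolving terms are sums of line bundles of
negative degree, and have cohomology only in degree $N$. So
$H^i(\wedge^j\widetilde\cE(t-d))$ vanishes for $i<N-j$, and for $i=N-j$ it is the
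kernel of
$$\sigma\colon H^N(\OO(t-(j+1)d))\to H^N({\mathcal G}(t-jd)).$$
By Serre duality this kernel is the dual of $(S/\ga)_{(j+1)d-N-1-t}$. We
conclude by induction on $j$, using the exact sequences
$0\to\wedge^j\cE\to\wedge^j\widetilde\cE\to\wedge^{j-1}\cE\to0$ and the vanishing
of $H^i(\OO(t-d))$ for $i<N$.
\end{proof}

\subsection{Review of the de Rham--Witt complex}\label{drw}
We use the following facts from \cite{Il,BLM}. Let $U$ be smooth and affine over
a finite field $k$. Then $W\Omega(U)$ is a differential graded algebra over
$W(k)$, functorial in $U$, without $p$-torsion and $p$-adically complete. It
computes crystalline cohomology. It has operators $F$ and $V$ satisfying
$$FV=VF=p,\quad F\dd V=\dd,\quad V\dd=p\,\dd V,\quad xVy=V(Fx\cdot y),\quad
F[g]=[g]^p,$$
where $[g]$ is the Teichm\"uller lift of a function $g$. The crystalline
Frobenius $\varphi$ is induced by $p^jF$ in degree $j$. The algebra is separated
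and complete for the filtration $\Fil^m={\rm Im}\,V^m+{\rm Im}\,\dd V^m$, and
there is a surjection $\pi\colon W\Omega(U)\to\Omega(U)$ with kernel $\Fil^1$.
Finally it is saturated: if $\dd x$ is divisible by $p$, then
$x\in{\rm Im}\,F$.

If $\dd Vw$ is divisible by $p$, so is $\dd w=F\dd Vw$, and then
$w\in{\rm Im}\,F$. Therefore
\begin{equation}\label{div}
x\in{\rm Im}\,V\ \text{ and }\ \dd x\in pW\Omega(U)\quad\Longrightarrow\quad
x\in pW\Omega(U).
\end{equation}

\begin{lemma}\label{sat}
Let $g\in\OO(U)$ be a non-zero-divisor and let $U_g=\{g\neq0\}$. The restriction
$W\Omega(U)\to W\Omega(U_g)$ is injective modulo $p$, and hence injective.
\end{lemma}

\begin{proof}
We first note that $\dd u\in\Fil^1$ implies $u\in{\rm Im}\,F+{\rm Im}\,V$.
Indeed, write $\dd u=Vu'+\dd Vu''$. The form $Vu'$ is closed, so it is divisible
by $p$ by \eqref{div}. Hence $u-Vu''\in{\rm Im}\,F$.

Since $\Omega(U)\to\Omega(U_g)$ is injective, an element of $W\Omega(U)$ that
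becomes divisible by $p$ on $U_g$ lies in $\Fil^1$. Let $x$ be such an element,
and suppose that $x=V^mu+\dd V^mv$ with $m\geq1$. We have $F^m\dd x=\dd u$ and
$F^mx=p^mu+\dd v$. So $\dd u$ and $\dd v$ become divisible by $p$ on $U_g$, and
lie in $\Fil^1$. Writing $u=Fu_1+Vu_2$ and $v=Fv_1+Vv_2$, we get
$$x=p\,(V^{m-1}u_1+\dd V^{m-1}v_1)+x',\qquad x'\in\Fil^{m+1},$$
and $x'$ again becomes divisible by $p$ on $U_g$. By induction and completeness,
$x\in pW\Omega(U)$.
\end{proof}

\section{Description of the family away from a subvariety}

We fix the constants
$$\kappa=(n+2)(n+3),\quad a=2\kappa,\quad\gamma=\binom{N+4}{4},\quad
\varepsilon^{-1}=\gamma\,(n+2)!\,(128na)^{n+2},$$
and we assume $c+1\leq\varepsilon d^{n+2}$. In particular $c<\dim S_d$, so $K$ is
infinite.

\subsection{Equations of low degree}
The following proposition is proved in Section~\ref{proofalg}.

\begin{prop}\label{alg}
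There are an integer $e\geq1$ with $nae<d$, forms $P_1,\dots,P_n\in S_e$ and a
reduced subscheme $Z\subset X_{\bar K}$ such that
\begin{enumerate}
\item $P_iS_m\subset\ga$ for all $i$ and all $m\geq(n+1)d-N-1-ae$,
\item the scheme $\Sigma=X\cap\{P_1=\dots=P_n=0\}$ has pure dimension $n$, and
$Z$ is the union of all but at most one of the irreducible components of
$\Sigma_{\bar K}$,
\item $\deg Z\leq Cc/d^n$, where $C$ depends only on $n$.
\end{enumerate}
\end{prop}

\subsection{Complexes with bounded poles}

\subsubsection{A model}\label{model}
After a finite separable extension of $K$, we may assume that
$\Gal(K^s/K\bar\FF_p)$ acts trivially on $H^{\fix}$ and that the irreducible
components $\Sigma_1,\dots,\Sigma_\nu$ of $\Sigma$ are geometrically irreducible.
Let $k$ be the algebraic closure of $\FF_p$ in $K$.

Choose a smooth affine geometrically connected $k$-variety $B$ with function
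field $K$, on which the coefficients of $f$ and of the $P_i$ are regular. We
take $B$ so small that the hypersurface $\cX\subset\cP=\PP^N_B$ defined by $f$
is smooth over $B$. We also require that the closures of the $\Sigma_i$ be flat
over $B$ with geometrically irreducible fibres, and that their union be the
common zero set of the $P_i$ in $\cX$. Then no $P_i$ vanishes identically on a
fibre of $\cX$.

\subsubsection{\v Cech complexes}\label{cech}
For non-empty subsets $I\subset\{0,\dots,N\}$ and $J\subset\{1,\dots,n\}$, put
$$U_I=\{x_i\neq0\text{ for all }i\in I\}\subset\cP,\qquad
g_{I,J}=\prod_{i\in J}\frac{P_i}{x_{\min I}^{\,e}}.$$
A {\em chart} is one of the pairs $(U_I,g_{I,J})$ or $(U_I\cap\cX,g_{I,J})$. We
give them the degrees $|I|+|J|-2$ and $|I|+|J|-1$ respectively. Suppose that a
group $E(U,g)$ is attached to each chart, compatibly with enlarging $I$,
enlarging $J$ and restricting to $\cX$. We write $\check C(E)$ for the total
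complex in these three directions, and $\delta$ for its differential.

For $s\geq0$ we define
$$\bar C_s^{j,\bullet}=\check C\big(g^{-s}\Omega^j(U)\big),\quad
C_s^{j,\bullet}=\check C\big([g]^{-s}W\Omega^j(U)\big),\quad
\widetilde C^{j,\bullet}=\check C\big(W\Omega^j(U_g)\big).$$
The map $\pi\colon C_s\to\bar C_s$ is surjective, and $\dd C_s\subset C_{s+1}$.
By Lemma~\ref{sat} we have $C_s\subset\widetilde C$ and
\begin{equation}\label{pure}
C_s\cap p\widetilde C=pC_s.
\end{equation}
The union $C_\infty=\bigcup_sC_s$ is a complex for the differential $D$ equal to
$\dd+(-1)^j\delta$ on $C_\infty^{j,\bullet}$. Its subcomplex $C_0$ computes
$H^\bullet_{\crys}(\cP,\cX)$, because the terms of $C_0$ do not depend on $J$.

\begin{lemma}\label{vanish}
After shrinking $B$, the map
$$H^{N-j}(\bar C_s^{j,\bullet})\to H^{N-j}(\bar C_{s+1}^{j,\bullet})$$
is zero for $n\leq j\leq N$ and $0\leq s<a$.
\end{lemma}

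\begin{proof}
These are finitely many maps of finitely generated $\OO(B)$-modules, so we may
work over $K$. For $s\leq a$, filtering $\bar C_s^{j,\bullet}$ by $|J|$ gives a
spectral sequence with
$$E_1^{r,i}=\bigoplus_{|J|=r+1}H^i\big(\cR^j(s|J|e)\big).$$
All the twists are at most $nae<d$. By Lemma~\ref{koszul} the terms with $i<N-j$
vanish, so $H^{N-j}(\bar C_s^{j,\bullet})$ injects into $E_1^{0,N-j}$, and hence
into
$$\bigoplus_{i=1}^n\left((S/\ga)_{(j+1)d-N-1-se}\right)^\vee.$$
On the $i$-th summand, passing from $s$ to $s+1$ is the transpose of
$$P_i\colon(S/\ga)_m\to(S/\ga)_{m+e},\qquad m=(j+1)d-N-1-(s+1)e.$$
This map is zero by assertion~1 of Proposition~\ref{alg}.
\end{proof}

We shrink $B$ accordingly. We then replace $k$ by a finite extension, which
preserves all the above properties, so that there is a point $b\in B(k)$.

\subsection{The inverse of Frobenius}
Let $\Psi$ be the operator on $C_\infty[1/p]$ equal to $p^{n-2-j}V$ on
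$C_\infty^{j,\bullet}[1/p]$. It commutes with $D$, since $V\dd=p\,\dd V$. It
preserves $C_0[1/p]$, where $\varphi\Psi=p^{n-1}$. The following proposition is
proved in Section~\ref{proofcontraction}.

\begin{prop}\label{contraction}
Let $\Lambda\subset H^N(C_\infty)[1/p]$ be the group of classes of the cocycles
that lie in $C_a$. Then $\Psi\Lambda\subset\Lambda$.
\end{prop}

\subsection{Passage to rigid cohomology}
Let $X_b\subset\PP=\PP^N_k$ be the fibre at $b$, and let $Y\subset\PP$ be the
common zero set of the specializations of the $P_i$. Put
$\PP^\circ=\PP\setminus Y$ and $X^\circ=X_b\setminus Y$. The rigid cohomology of
the pair $(\PP^\circ,X^\circ)$ has finite dimension over $W(k)[1/p]$ by
\cite{B2}. The following proposition is proved in Section~\ref{proofrigid}.

\begin{prop}\label{rigid}
There is a linear map
$\theta\colon H^N(C_\infty)[1/p]\to H^N_{\rig}(\PP^\circ,X^\circ)$ such that
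\begin{enumerate}
\item on the classes coming from $C_0$, it is the restriction
$$H^N_{\crys}(\cP,\cX)[1/p]\to H^N_{\crys}(\PP,X_b)[1/p]
=H^N_{\rig}(\PP,X_b)\to H^N_{\rig}(\PP^\circ,X^\circ),$$
\item the set $\theta(\Lambda)$ is bounded.
\end{enumerate}
\end{prop}

\section{Global description of the fixed part}

Let $q=|k|$ and let $\Phi$ be the $q$-Frobenius, which acts linearly on rigid
cohomology. The {\em slopes} of $\Phi$ are the $p$-adic valuations of its
eigenvalues, normalized so that $q$ has valuation $1$. A class of degree $2n$ is
{\em primitive} if it is orthogonal to $h^n$. The boundary map identifies
$H^{2n}_{\rig}(X_b)_{\prim}$ with $H^N_{\rig}(\PP,X_b)$.

\subsection{Review of weights}\label{weights}
We use the following known results.
\begin{enumerate}
\item[(a)] The relative crystalline cohomology of a smooth projective morphism
to $B$ comes, after inverting $p$, from an overconvergent $F$-isocrystal
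\cite{La}. Overconvergent $F$-isocrystals form a full subcategory of convergent
ones \cite{K1}.
\item[(b)] For a smooth projective variety over a finite field, Frobenius has
the same characteristic polynomial on crystalline and on $\ell$-adic $H^i$. In
particular both are pure of weight $i$ \cite{KM}.
\item[(c)] A pure overconvergent $F$-isocrystal on $B$ is semisimple as an
overconvergent isocrystal. If a pure lisse $\ell$-adic sheaf has the same
characteristic polynomials at all closed points, then its space of sections over
$B_{\bar k}$ has the same dimension as the space of horizontal sections of the
isocrystal. Both dimensions are read off the poles of the same $L$-function. See
\cite[\S3]{DA}.
\item[(d)] If $T$ is closed in a smooth $k$-variety $U$, then
$H^i_{T,\rig}(U)$ has weights at least $i$ \cite{Chi,K2}. If $T$ has pure
codimension $n$ and geometrically irreducible components, then
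$H^{2n}_{T,\rig}(U)$ is spanned by their cycle classes \cite{B2,Pe}. On a smooth
projective variety, cycle classes compute intersection numbers \cite{Pe}.
\end{enumerate}

\subsection{The crystalline fixed part}
By (a), the primitive middle cohomology of $\cX/B$ is an overconvergent
$F$-isocrystal $\mathcal H$. Let $M\subset H^{2n}_{\rig}(X_b)_{\prim}$ be the space
of values at $b$ of its horizontal sections. It is stable under $\varphi$.

\begin{lemma}\label{fixed}
\begin{enumerate}
\item We have $\dim M=\dim H^{\fix}_{\prim}$.
\item The cup product is non-degenerate on $M$.
\item The image of $H^N_{\crys}(\cP,\cX)[1/p]$ in $H^N_{\rig}(\PP,X_b)$ contains
$M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Section~\ref{model}, $H^{\fix}$ is the space of invariants of
$\pi_1(B_{\bar k})$ in $H$. Assertion~1 therefore follows from (b) and (c).

By (c), $\mathcal H$ is the direct sum of the constant isocrystal with fibre $M$
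and an isocrystal with no non-zero constant quotient. The cup product is a
perfect horizontal pairing, so these summands are orthogonal. This gives
assertion~2.

Lift $B$ to a smooth affine formal scheme over $W(k)$, and lift $f$. Then
$H^\bullet_{\crys}(\cP,\cX)$ is the de Rham cohomology of the lifted pair. After
inverting $p$, the cohomology of this pair relative to the base vanishes in
degrees less than $N$, by weak Lefschetz. In degree $N$ it is the module with
connection defined by $\mathcal H$. The Leray spectral sequence therefore
identifies $H^N_{\crys}(\cP,\cX)[1/p]$ with the horizontal sections of that
module. This gives assertion~3.
\end{proof}

\subsection{Study of the slopes}
Let $\sigma_i=[\Sigma_i]-(\deg\Sigma_i/d)\,h^n$. These are primitive cycles with
rational coefficients on $X$, and they specialize to cycles $\sigma_{i,b}$ on
$X_b$.

\begin{prop}\label{crysalg}
The space $M$ is contained in the span of the classes of the $\sigma_{i,b}$.
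\end{prop}

\begin{proof}
Let $\rho\colon M\to H^N_{\rig}(\PP^\circ,X^\circ)$ be the restriction, and let
$M_0$ be its kernel, which is stable under $\varphi$.

We first show that $M_0$ lies in the span of the $\sigma_{i,b}$. Let
$\lambda\in M_0$. By the exact sequence of the pair, $\lambda|_{X^\circ}$ is the
restriction of some $\beta\in H^{2n}_{\rig}(\PP^\circ)$. By (b) and (d), $\Phi$
has no eigenvalue in common on $H^{2n}_{\rig}(X_b)$ and
$H^{2n+1}_{Y,\rig}(\PP)$. Choose a polynomial $R$ such that $R(\Phi)$ is the
identity on the first space and zero on the second. Then $R(\Phi)\beta$ extends
to $\PP$, so it is a multiple of $h^n$, and it still restricts to
$\lambda|_{X^\circ}$. Hence $\lambda$ differs from a multiple of $h^n$ by a class
supported on $X_b\cap Y$. By (d), it is a combination of $h^n$ and the
$\sigma_{i,b}$. The coefficient of $h^n$ is zero since $\lambda$ is primitive.
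In particular $\Phi$ acts on $M_0$ as $q^n$.

We next bound the slopes of $M/M_0$. Let $\lambda\in M$. By Lemma~\ref{fixed},
after multiplication by a power of $p$ it is the restriction of the class of a
cocycle $x\in C_0\subset C_a$. By Proposition~\ref{contraction}, the classes
$\Psi^m[x]$ lie in $\Lambda$ for all $m\geq0$. By Proposition~\ref{rigid}, the
sequence
$$\rho\big((p^{n-1}\varphi^{-1})^m\lambda\big)=\theta(\Psi^m[x])$$
is bounded. So every forward orbit of $q^{n-1}\Phi^{-1}$ on $M/M_0$ is bounded,
and the slopes of $M/M_0$ are at most $n-1$.

Finally, $\Phi$ multiplies the cup product by $q^{2n}$, and this product is
non-degenerate on $M$. Hence $\det(\Phi|M)=\pm q^{n\dim M}$. Taking valuations,
$$n\dim M\leq n\dim M_0+(n-1)\dim(M/M_0),$$
which forces $M=M_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The matrix of intersection numbers $(\sigma_i\cdot\sigma_j)$ has rational
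entries, and it is the same on $X$ and on $X_b$. By Proposition~\ref{crysalg} and
assertion~2 of Lemma~\ref{fixed}, its rank is at least $\dim M$, which equals
$\dim H^{\fix}_{\prim}$.

It is also the Gram matrix of the $\ell$-adic classes of the $\sigma_i$, which
lie in $H^{\fix}_{\prim}$. These classes therefore span $H^{\fix}_{\prim}$, and the
cup product is non-degenerate there. So $H^{\fix}$ is non-degenerate and is
spanned by $h^n$ and the $[\Sigma_i]$. Since $[\Sigma]=e^nh^n$ is a combination of
all the $[\Sigma_i]$ with positive coefficients, any one of them can be omitted.
Assertions~2 and~3 of Proposition~\ref{alg} complete the proof. \qed

\section{Proof of Proposition~\ref{alg}}\label{proofalg}

We write $h_T$ for the Hilbert function of a projective scheme $T$. If $T$ is
integral of dimension $r$ over $\bar K$, a general projection maps it
birationally onto a hypersurface of the same degree in $\PP^{r+1}$. Hence $h_T$
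is at least the Hilbert function of such a hypersurface.

\subsection{A linear system of low degree}
Put $\mu=d/(8na)$. The hypothesis on $c$ reads
$(\mu/16)^{n+2}\geq\gamma\,(n+2)!\,(c+1)$. So $\mu\geq16$, and we can choose an
integer $t\equiv d\pmod4$ with $\mu/2\leq t\leq\mu-1$. We then have
\begin{equation}\label{small}
\gamma c<\binom{t+n+2}{n+2}.
\end{equation}
Put $e=t+1$, so that $nae\leq d/8$, and put $u=(d-t)/4$.

Consider the $\gamma$ monomials $Q$ that are $u$-th powers of monomials of degree
$4$, and let
$$L=\{P\in S_t\mid PQ\in\ga_d\text{ for all these }Q\}.$$
By Section~\ref{ideal}, $L$ has codimension at most $\gamma c$ in $S_t$.

If a monomial $\prod x_i^{m_i}$ has degree $m\geq(N+4)u$, then
$\sum\lfloor m_i/u\rfloor>m/u-(N+1)\geq3$, so it is divisible by one of the $Q$.
Thus $LS_m\subset\ga$ for $m\geq(N+4)u$. Since $N+1\leq ae\leq d/8$, we have
$$(n+1)d-N-1-ae\geq\Big(n+\frac34\Big)d\geq\frac{N+4}{4}\,d\geq(N+4)u.$$
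So assertion~1 holds for any choice of the $P_i$ in $S_1L\subset S_e$.

\subsection{The base locus}

\begin{lemma}\label{base}
The base locus $\Delta$ of $L$ on $X_{\bar K}$ has dimension at most $n$.
\end{lemma}

\begin{proof}
Suppose that $\Delta$ contains an integral subvariety $T$ of dimension $n+1$. It
has a class in $H^{2n-2}(X_{\bar K},\ZZ_{\ell}(n-1))$ for every $\ell\neq p$, and in
$H^{2n-2}_{\crys}(X_{\bar K}/W(\bar K))$ \cite{Gro}. These modules are generated by
$h^{n-1}$ \cite[XI]{SGA7}, so $d$ divides $\deg T$. In particular $\deg T>t$, and
$h_T(t)\geq\binom{t+n+2}{n+2}$. But $L$ vanishes on $T$, so $h_T(t)\leq\gamma c$.
This contradicts \eqref{small}.
\end{proof}

Let $Z$ be the union of the $n$-dimensional components of $\Delta$, with its
reduced structure. The system $S_1L$ defines an immersion of
$X_{\bar K}\setminus\Delta$. By Bertini's theorem, general members $P_1,\dots,P_n$
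of it cut out an irreducible subvariety of dimension $n$ in this open set. They
can be chosen over the infinite field $K$. Every component of $\Sigma_{\bar K}$
has dimension at least $n$, so Lemma~\ref{base} gives assertion~2.

\subsection{The degree of $Z$}
Suppose $Z\neq\emptyset$. A general linear space of codimension $n$ meets $Z$ in
$\deg Z$ distinct points. They lie on a zero-dimensional complete intersection of
type $(d,e,\dots,e)$ in $\PP^{n+1}$. As $d+ne<2d$, they impose independent
conditions on forms of every degree at least $2d$. For a general hyperplane $H'$
we have $h_Z(m)-h_Z(m-1)\geq h_{Z\cap H'}(m)$. Applying this $n$ times gives
$$h_Z(3d)\geq\binom{d+n}{n}\deg Z\geq\frac{d^n}{n!}\deg Z.$$
On the other hand, $h_Z(m)/\dim S_m$ is non-increasing in $m$, by Macaulay's
theorem on the growth of Hilbert functions. Hence
$$h_Z(3d)\leq(3d/t)^Nh_Z(t)\leq(48na)^N\gamma c.$$
Assertion~3 follows, with $C=n!\,\gamma\,(48na)^N$. \qed

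\section{Proof of Proposition~\ref{contraction}}\label{proofcontraction}

A cocycle of degree $N$ in $C_\infty$ is a sequence $x=(x_0,\dots,x_N)$, with
$x_j\in C_\infty^{j,N-j}$, such that
\begin{equation}\label{cocycle}
\delta x_0=0,\qquad\dd x_{j-1}=\pm\delta x_j\quad(1\leq j\leq N),\qquad\dd x_N=0.
\end{equation}
We say that $x$ has {\em level} $r$ if $x_j\in p^{r-1-j}V\widetilde C$ for all
$j<r$. This is the Nygaard filtration \cite{Ny}.

\begin{lemma}\label{step}
Let $n\leq j\leq N$ and $0\leq s<a$. Let $x\in C_s$ be a cocycle of degree $N$
with $x_{j-1}\in V\widetilde C$. Then $x$ is cohomologous in $C_\infty$ to a
cocycle $x'\in C_{s+2}$ such that $x'_i=x_i$ for $i<j-1$ and
$x'_{j-1},x'_j\in V\widetilde C$.
\end{lemma}

\begin{proof}
The map $\pi$ kills $\dd V\widetilde C$. So $\pi x_j$ is a $\delta$-cocycle of
$\bar C_s^{j,N-j}$, by \eqref{cocycle}. By Lemma~\ref{vanish} and the surjectivity
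of $\pi$, there is $y\in C_{s+1}^{j,N-j-1}$ such that $\pi$ kills the element
$w=(x-Dy)_j$ of $C_{s+1}$. For $j=N$ this means $y=0$.

On each chart $(U,g)$ we can therefore write
$$w=[g]^{-s-1}(Vu+\dd Vv),\qquad u,v\in W\Omega(U).$$
Let $z\in C_{s+1}^{j-1,N-j}$ be the cochain with components $[g]^{-s-1}Vv$. The
image of $V$ is an ideal of $W\Omega(U_g)$. Hence $z\in V\widetilde C$, and the
Leibniz rule gives $w-\dd z\in V\widetilde C$.

Put $x'=x-Dy-Dz$. It lies in $C_{s+2}$, and it differs from $x$ only in the
components $j-1$, $j$ and $j+1$. Both $x'_{j-1}=x_{j-1}\pm\delta z$ and
$x'_j=w-\dd z$ lie in $V\widetilde C$.
\end{proof}

\begin{lemma}\label{divide}
Let $n\leq r\leq N+1$, and let $x\in C_s$ be a cocycle of degree $N$ and level
$r$. Put $s'=s+2(N+1-r)$ and suppose $s'\leq a$. Then $x$ is cohomologous to
$px'$, where $x'\in C_{s'}$ is a cocycle of level $r-1$.
\end{lemma}

\begin{proof}
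Apply Lemma~\ref{step} successively for $j=r,\dots,N$. We may then assume that
$x$ lies in $C_{s'}$, still has level $r$, and has all its components in
$V\widetilde C$.

Since $\dd x_N=0$, \eqref{div} gives $x_N\in p\widetilde C$. If
$x_j\in p\widetilde C$, then $\dd x_{j-1}\in p\widetilde C$ by \eqref{cocycle}, and
\eqref{div} gives $x_{j-1}\in p\widetilde C$. So $x=px'$, and $x'\in C_{s'}$ by
\eqref{pure}. As $\widetilde C$ has no $p$-torsion, $x'$ is a cocycle of level
$r-1$.
\end{proof}

\noindent{\bf End of the proof of Proposition~\ref{contraction}.}
Let $x\in C_a=C_{2\kappa}$ be a cocycle of degree $N$. The cocycle
$$p^{N+2-n}\Psi x=(p^{N-j}Vx_j)_{0\leq j\leq N}$$
has level $N+1$. It lies in $C_\kappa$, because
$$V\big([g]^{-2\kappa}\omega\big)=[g]^{-\kappa}\,V\big([g]^{(p-2)\kappa}\omega\big).$$
Apply Lemma~\ref{divide} to it for $r=N+1,N,\dots,n$ in turn. The order of pole
increases in total by $2(0+1+\dots+(n+2))=\kappa$, so it never exceeds $a$. There
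are $N+2-n$ steps. Hence $p^{N+2-n}\Psi x$ is cohomologous to $p^{N+2-n}x'$ for
some cocycle $x'\in C_a$, and $\Psi[x]=[x']\in\Lambda$. \qed

\section{Proof of Proposition~\ref{rigid}}\label{proofrigid}

Restriction to the fibre at $b$ maps each $C_s$ to the corresponding group for
that fibre. We may therefore assume $B={\rm Spec}\,k$.

\subsection{A completion}
The following construction is modelled on Berthelot's algebras of overconvergent
functions \cite[\S4.2]{B1}. Let $A$ be a graded-commutative differential algebra
over $W(k)$ and let $\tilde g\in A^0$. We call the pair $(A,\tilde g)$
{\em regular} if $A$ has no $p$-torsion and $\tilde g$ is a non-zero-divisor on
$A/p$. For such a pair, put
$$G=\tilde g^{\,p^2},\qquad A'=A[\tau]/(G\tau-p).$$
The sequence $(p,G\tau-p)$ is regular on $A[\tau]$, so $A'$ has no $p$-torsion. As
$G$ divides $p$ in $A'$, it follows that $A'$ is the subalgebra of $A[1/G]$
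generated by $A$ and $\tau=p/G$. It is stable under $\dd$, since
\begin{equation}\label{dtau}
\dd\tau=-p\,\tau^2\,\tilde g^{\,p^2-1}\dd\tilde g.
\end{equation}
Let $A^\sharp$ be the $p$-adic completion of $A'$.

\begin{lemma}\label{sharp}
A morphism of regular pairs that is a quasi-isomorphism $A_1\to A_2$ induces a
quasi-isomorphism $A_1^\sharp\to A_2^\sharp$.
\end{lemma}

\begin{proof}
Multiplication by $G$ is an injective endomorphism of the complex $A/p$. By
\eqref{dtau}, we have a decomposition of complexes
$$A^\sharp/p=A/p\ \oplus\ \bigoplus_{i\geq1}\tau^i\,A/(p,G).$$
The map $A_1\to A_2$ is a quasi-isomorphism modulo $p$, hence also modulo $(p,G)$.
So $A_1^\sharp\to A_2^\sharp$ is a quasi-isomorphism modulo $p$. The lemma follows,
as both complexes are $p$-adically complete and without $p$-torsion.
\end{proof}

\subsection{Construction of $\theta$}
Let $\mathfrak P$ be the formal projective space over $W(k)$, with the Frobenius
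lift $x_i\mapsto x_i^p$. Lift $f$ and the $P_i$ to $W(k)$. We obtain a smooth lift
$\mathfrak X\subset\mathfrak P$ of $X_b$, and a lift $(\mathfrak U,\tilde g)$ of
each chart $(U,g)$.

To each chart we attach a differential graded algebra $A(U)$. If $U=U_I$, it is
the de Rham complex $\Omega(\mathfrak U_I)$ over $W(k)$. If $U=U_I\cap X_b$, it is
${\mathcal D}\otimes\Omega(\mathfrak U_I)$, where $\mathcal D$ is the completed
divided power envelope of $U$ in $\mathfrak U_I$. We have quasi-isomorphisms of
differential graded algebras
\begin{equation}\label{zigzag}
\Omega(\mathfrak U)\longleftarrow A(U)\longrightarrow W\Omega(U).
\end{equation}
They are the usual comparisons with crystalline cohomology, \cite[\S7]{BO} and
\cite[II.1.4]{Il}. The second is defined by the Frobenius lift. As that lift is
global, both are compatible with the restriction maps between charts.

The three algebras form regular pairs with the images of $\tilde g$. For
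$\mathcal D$ this holds because it has no $p$-torsion and ${\mathcal D}/p$ is free
over $\OO(U_I)/(f^p)$. For $W\Omega(U)$ it follows from Lemma~\ref{sat}, since
$\tilde g$ is invertible in $W\Omega(U_g)$. The construction $\sharp$ is also
compatible with the restriction maps, because $\tilde g_{I,J}$ divides
$\tilde g_{I',J'}$ on $\mathfrak U_{I'}$ when $I\subset I'$ and $J\subset J'$. By
Lemma~\ref{sharp} we obtain, for the total complexes, an isomorphism
\begin{equation}\label{integral}
H^N\big(\check C(W\Omega(U)^\sharp)\big)\simeq
H^N\big(\check C(\Omega(\mathfrak U)^\sharp)\big).
\end{equation}

The element $[g]-\tilde g$ of $W\Omega^0(U)$ lies in the image of $V$, so its
$p$-th power is divisible by $p$. Hence $[g]^p\equiv\tilde g^{\,p}$ modulo $p$, and
for some $w\in W\Omega^0(U)$ we have
$$[g]^{p^2}=G+p^2w=G\,(1+p\tau w).$$
The last factor is a unit of $W\Omega(U)^\sharp$, so $[g]$ divides $p$ in this
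algebra. By localization we get a morphism of complexes
\begin{equation}\label{localize}
C_\infty\to\check C(W\Omega(U)^\sharp)[1/p],
\end{equation}
which maps $p^sC_s$ into $\check C(W\Omega(U)^\sharp)$.

For $m\geq1$, let ${\mathcal C}_m$ be the total \v Cech complex of the de Rham
complexes of the affinoids $\{|\tilde g|^m\geq|p|\}$ in the generic fibres of the
$\mathfrak U$. It is a complex of Banach spaces. We have
${\mathcal C}_{p^2}=\check C(\Omega(\mathfrak U)^\sharp)[1/p]$, and
$\check C(\Omega(\mathfrak U)^\sharp)$ is bounded in it. As $m$ grows, these
affinoids form a cofinal system of strict neighbourhoods of the tube of $U_g$.
The open sets $\{P_i\neq0\}$ cover $\PP^\circ$. So $\varinjlim_m{\mathcal C}_m$ is
the \v Cech complex computing $H^\bullet_{\rig}(\PP^\circ,X^\circ)$
\cite[\S1]{B2}.

We define $\theta$ by composing \eqref{localize}, \eqref{integral} and the map
${\mathcal C}_{p^2}\to\varinjlim{\mathcal C}_m$. On $C_0$ it is given by
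\eqref{zigzag}, followed by the restriction of forms on $\mathfrak P$ and
$\mathfrak X$. This proves assertion~1.

\subsection{Boundedness}
Let $\mathcal Z$ be the Banach space of cocycles of degree $N$ in
${\mathcal C}_{p^2}$. The isomorphism \eqref{integral} holds before inverting $p$.
So every element of $p^a\theta(\Lambda)$ is represented by a cocycle of
$\check C(\Omega(\mathfrak U)^\sharp)$, and these cocycles form a bounded subset of
$\mathcal Z$. Assertion~2 therefore follows from the next lemma.

\begin{lemma}
The map ${\mathcal Z}\to H^N_{\rig}(\PP^\circ,X^\circ)$ is continuous.
\end{lemma}

\begin{proof}
The target has finite dimension. Choose a subspace $E\subset\mathcal Z$ that maps
isomorphically onto the image of $\mathcal Z$. For $m\geq p^2$, consider the Banach
space
$${\mathcal B}_m=\{(z,z',y)\in{\mathcal Z}\times E\times{\mathcal C}_m^{N-1}\mid
z=z'+Dy\text{ in }{\mathcal C}_m^N\}.$$
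The images of the first projections ${\mathcal B}_m\to\mathcal Z$ cover
$\mathcal Z$. By Baire's theorem one of them is not meagre. By the open mapping
theorem the corresponding projection is surjective and open. Hence $\|z'\|$ is
bounded by a constant times $\|z\|$, where $z'$ is the unique element of $E$ with
the same class as $z$.
\end{proof}

\section{Proofs of Theorems~\ref{nl} and~\ref{barrier}}

\subsection{Proof of Theorem~\ref{nl}}
Put $c_0=\binom{d+n}{n}-(n+1)^2$, with $d\geq3$. Let $\mathcal N$ be the
irreducible variety of forms that vanish on some $n$-plane. A general form
vanishing on $\Pi=\{y_0=\dots=y_n=0\}$ is $\sum y_iA_i$, where the $A_i$ have no
common zero on $\Pi$. Its hypersurface is smooth along $\Pi$, and smooth elsewhere
by Bertini's theorem. The $A_i|_\Pi$ form a regular sequence of degree
$d-1\geq2$, so they have no linear syzygy, and $\Pi$ is isolated among the
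$n$-planes of the hypersurface. Hence $\mathcal N$ has codimension $c_0$. The class
of $\Pi$ is not a multiple of $h^n$, since otherwise its self-intersection would
be $1/d$. So the generic point of $\mathcal N$ gives a case of equality.

Now suppose that $c(f)\leq c_0$ and $H^{\fix}\neq\QQ_\ell h^n$. For $d$ large,
Theorem~\ref{main} applies. It shows that $X_{\bar K}$ contains an integral
subvariety $T$ of dimension $n$ whose degree is bounded in terms of $n$. The
number of coefficients of the Chow form of $T$ is then at most some $C'$ depending
only on $n$. So $T$ is defined over an algebraically closed field of transcendence
degree at most $C'$. The form $f$ lies in a linear subspace of codimension
$h_T(d)$ defined over that field, whence
$$c(f)\geq h_T(d)-C'.$$
If $\deg T\geq2$, then $h_T(d)\geq\binom{d+n}{n}+\binom{d+n-1}{n}$ by the remark
opening Section~\ref{proofalg}. This contradicts $c(f)\leq c_0$ for $d$ large. So
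$T$ is an $n$-plane and $f\in\mathcal N$. Since $c(f)\leq c_0$, the form $f$ is the
generic point of $\mathcal N$. \qed

\subsection{Proof of Theorem~\ref{barrier}}
For $n=1$ the condition on $c(f)$ is empty, so we assume $n\geq2$. Let
$f_0(x_0,\dots,x_3)$ define a smooth surface $T$ of degree $d$ over a finitely
generated field. Call the other coordinates of $\PP^N$
$y_1,\dots,y_{n-1},z_1,\dots,z_{n-1}$, and put
$$f=f_0+\sum_{i=1}^{n-1}y_iA_i,$$
where the coefficients in $f$ of the monomials involving some $y_i$ are new
independent indeterminates. Then $c(f)\leq\binom{d+n+2}{n+2}$.

The section $X\cap\{y=0\}$ is the cone over $T$ with vertex $\PP^{n-2}$. The
hypersurface $X$ is smooth off this cone by Bertini's theorem. It is smooth on
the cone minus the vertex because $T$ is smooth, and on the vertex because the
$n-1$ forms $A_i$ have no common zero there. The family of $(n-1)$-planes of the
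cone defines a correspondence
$$\Gamma\colon H^2(T_{\bar K},\QQ_\ell(1))\to H,$$
which sends a curve to the cone over it.

We claim that ${}^t\Gamma\circ\Gamma$ is multiplication by $(1-d)^{n-1}$ on the
primitive cohomology of $T$. The forms $f$ of the above shape for which $T$ and
$X$ are smooth are parametrized by an open subset of an affine space over
$\ZZ[1/\ell]$. On it, ${}^t\Gamma\circ\Gamma$ is an endomorphism of a lisse sheaf.
Over $\mathbb C$, the monodromy representation on $H^2(T)_{\prim}$ is absolutely
irreducible of dimension greater than $1$, by Lefschetz theory. So
${}^t\Gamma\circ\Gamma$ acts on $H^2(T)_{\prim}$ by a scalar, which is the same on
every fibre.

We compute it on a complex surface containing two lines $l$ and $l'$ that meet.
We have $(l-l')^2=2(1-d)$. If two $n$-planes of $X$ meet in a $\PP^m$, their excess
bundle is the kernel of a surjection $\OO(1)^{m+1}\to\OO(d)$, so their intersection
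number is $(1-(1-d)^{m+1})/d$. Taking $m=n$ and $m=n-1$ gives
$(\Gamma l-\Gamma l')^2=2(1-d)^n$. This proves the claim.

Let $\alpha$ be a primitive Tate class on $T$. Then $\Gamma\alpha$ is a Tate class
on $X$, and it is algebraic by hypothesis. Hence
$\alpha=(1-d)^{1-n}\,{}^t\Gamma(\Gamma\alpha)$ is algebraic over $\bar K$. The
N\'eron--Severi group does not change under extension of algebraically closed
fields, so the Tate conjecture holds for $T$. \qed

\end{document}
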